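\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Sq}{\mathsf{S}}
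\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Wandering domains for almost every parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Wandering domain, heteroclinic cycle, phase sequence, Salem number}
\subjclass{Primary 37F80; Secondary 37C29, 37F10, 11K16}

\begin{abstract}
Astorg and Boc Thaler constructed wandering domains for skew-products of
$\CC^2$ under a Diophantine condition, which allows only countably many
values of an exponent $\alpha>1$ attached to the map. We prove that, in
another family, wandering domains exist for almost every value of the
analogous exponents. Among the real polynomial maps of large degree that
preserve the four lines bounding a square, there is a non-empty open set in
which Lebesgue-almost every map has wandering Fatou components. These
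components contain almost every point of an open subset of $\R^2$. No
parabolic point and no resonance is used.

For polynomial skew-products tangent to the identity, we show that a phase
sequence converging to a cycle, or staying close to one, yields a wandering
domain. This settles a point left open by Chen, Ye and Zheng, and it applies
to all Salem numbers. For suitable fiber polynomials, the exponents carrying
wandering domains form a locally dense set whose Hausdorff dimension is as
close to $1$ as we wish.
\end{abstract}
\maketitle

\section{Introduction}

Sullivan's theorem \cite{Sullivan} rules out wandering Fatou components for
rational maps of the sphere. It fails in dimension two, and one would like
to know how often. Two mechanisms are known for polynomial maps of $\CC^2$.
The first is parabolic implosion \cite{ABDPR,ABP,ABT}. It requires an exact
resonance at a parabolic point. The resulting domains survive perturbations
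that keep the resonance, but the resonance confines the maps to countably
many hypersurfaces. The second is due to Berger and Biebler \cite{BB}. They
perturb homoclinic tangencies infinitely many times and obtain a locally
dense set of real H\'enon maps. They also ask for lower bounds on the
Hausdorff dimension of such sets of parameters.

The arithmetic behind the first mechanism is most visible for the
skew-products $f=(p,q)$ of Astorg and Boc Thaler \cite{ABT}, given by
\begin{equation}\label{eq:skew}
\left\{
\begin{aligned}
p(z)&=z-z^2+az^3+O(z^4),\\
q(z,w)&=w+w^2+bz^2+b_{0,3}w^3+b_{3,0}z^3+O(\|(z,w)\|^4),
\end{aligned}
\right.
\end{equation}
with $b>\frac14$ and $b_{0,3}-a\in\R$. Put
\[
\alpha=\exp\frac{\pi}{\sqrt{b-1/4}},\qquad
\beta=(b_{0,3}-a)(\alpha-1),\qquad
\theta=\frac{\beta\ln\alpha}{\alpha-1}.
\]
A strictly increasing sequence of positive integers $(n_k)$ is
\emph{admissible} if its \emph{phases}
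$\sigma_k=n_{k+1}-\alpha n_k-\beta\ln n_k$ are bounded. The phases
\emph{converge to a cycle} if, for some $\ell\ge1$, they converge along each
residue class of $k$ modulo $\ell$.

\begin{theorem}[{\cite[Theorems 1.6 and 1.10]{ABT}, \cite[Main Theorem]{CYZ}}]
\label{t:known}
If some admissible sequence has convergent phases, then $f$ has a wandering
domain. The phases can converge to a cycle for only countably many $\alpha$.
For algebraic $\alpha$, they can do so if and only if $\alpha$ is a Pisot
number and $\theta\in\Q$.
\end{theorem}

Convergent phases are also assumed in Boc Thaler's construction of Fatou
components for maps that are not skew-products \cite{BT}. Astorg and Boc
Thaler ask whether their condition is necessary, and they expect that a
generic $\alpha$ gives no wandering domain. This suggests the following
question.

\begin{question}\label{q:main}
Does a wandering domain require an arithmetic condition on the exponent that
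governs its return times? Can wandering domains occur for a set of exponents
of positive measure?
\end{question}

We show that no such condition is required, and that almost every exponent
can occur. Let $\cP_d$ be the affine space of real polynomial maps of degree
at most $d$ that send each of the four lines $x=\pm1$, $y=\pm1$ into itself.
These are the maps
\begin{equation}\label{eq:family}
f(x,y)=\bigl(x+(1-x^2)A(x,y),\ y+(1-y^2)B(x,y)\bigr)
\end{equation}
with $A,B\in\R[x,y]$ of degree at most $d-2$. Let $\Sq=[-1,1]^2$. We write
$\cB(f)$ for the set of points whose orbit stays in the interior of $\Sq$
and tends to $\partial\Sq$.

\begin{theorem}[Main Theorem]\label{t:main}
For every sufficiently large $d$, there is a non-empty open set
$\cU_d\subseteq\cP_d$ with the following properties.
\begin{enumerate}
\item For every $f\in\cU_d$, the vertices of $\Sq$ are hyperbolic saddles,
and $\cB(f)$ contains all interior points of $\Sq$ close enough to
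$\partial\Sq$.
\item For Lebesgue-almost every $f\in\cU_d$, Lebesgue-almost every point of
$\cB(f)$ lies in a wandering Fatou component of $f\colon\CC^2\to\CC^2$. On
these components, all orbits are bounded and all limit maps are constant.
\end{enumerate}
\end{theorem}

Almost every map in $\cP_d$ extends to a holomorphic endomorphism of
$\mathbb{P}^2$. The eight multipliers at the vertices are independent affine
functions on $\cP_d$. Fubini's theorem therefore gives the following.

\begin{corollary}
There is a non-empty open subset of $\R^8$ almost every point of which is
the list of multipliers at the vertices of a map \eqref{eq:family} that
extends to $\mathbb{P}^2$ and has a wandering domain accumulating on
$\partial\Sq$.
\end{corollary}

\begin{remark}
Let $\lambda_i<1<\mu_i$ be the multipliers at the vertex of index
$i\in\Z/4$, and put $\alpha_i=-\ln\lambda_i/\ln\mu_{i+1}$. The successive
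times $m_k$ that an orbit in $\cB(f)$ spends near the vertices satisfy
$m_{k+1}=\alpha_km_k+O(1)$. Thus $(m_{4k})$ is an admissible sequence for
the exponent $\alpha_0\alpha_1\alpha_2\alpha_3$ and $\beta=0$. By Theorem
\ref{t:known}, for almost every $f$ its phases do not converge to a cycle.
\end{remark}

We also answer the first half of Question \ref{q:main} within the class
\eqref{eq:skew}. Chen, Ye and Zheng \cite{CYZ} left open whether convergence
to a cycle is enough for a wandering domain. For polynomial maps it is, and
less is needed. Recall that a \emph{Salem number} is an algebraic integer
$\alpha>1$ whose other conjugates lie in the closed unit disc, with at least
one on its boundary.

\begin{theorem}\label{t:cycle}
Let $f$ be a polynomial map of the form \eqref{eq:skew} such that the
leading coefficient of $q$, as a polynomial in $w$, is constant. Then $f$
has a wandering domain in each of the following cases.
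\begin{enumerate}
\item The phases of some admissible sequence converge to a cycle.
\item $\alpha$ is a Pisot number or a Salem number, and $\theta\in\Q$.
\end{enumerate}
\end{theorem}

\begin{example}
Let $\alpha=1.17628\ldots$ be Lehmer's number, which is a Salem number. The
quadratic map
\[
(z,w)\longmapsto\Bigl(z-z^2,\ w+w^2+
\Bigl(\frac14+\frac{\pi^2}{(\ln\alpha)^2}\Bigr)z^2\Bigr)
\]
has a wandering domain, although no phase sequence converges to a cycle.
\end{example}

\begin{theorem}\label{t:dim}
For every $t<1$, there are a polynomial $q_0(w)=w+w^2+O(w^4)$ and an
interval $I\subseteq(1,\infty)$ with the following property. For every
$\beta\in\R$, the set of $\alpha$ for which the map
$(z-z^2+az^3,\,q_0(w)+bz^2)$ with invariants $(\alpha,\beta)$ has a
wandering domain has Hausdorff dimension at least $t$ in every subinterval
of $I$.
\end{theorem}

The Main Theorem has limits. It does not give positive measure in the space
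of all polynomial maps, and the degree is not explicit. Its maps are not
skew-products, and the expectation of Astorg and Boc Thaler for generic
skew-products remains open.

In the Main Theorem, $\partial\Sq$ is an attracting heteroclinic cycle, as
in Bowen's example \cite{Takens}. Return maps with a phase variable are
familiar for periodically forced cycles; see \cite{LR}. Ours involves two
functions: an analogue of the horn map, and an analogue of the coupling term
in the Lavaurs maps of \cite{BT}. We make both functions almost constant
outside a thin set of phases. Two consecutive good phases then contract
strongly in both directions. Bad phases cannot be avoided, and each phase
depends on the whole past of the orbit. The main work is to prove that good
pairs nevertheless have positive frequency for almost every parameter. For
this we subdivide the parameter interval in the manner of Yomdin
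\cite{Yomdin}.

Section \ref{s:main} contains the proof of the Main Theorem. Section
\ref{s:skew} contains the proofs of Theorems \ref{t:cycle} and \ref{t:dim}.

\section{Proof of the Main Theorem}\label{s:main}

We will deduce the Main Theorem from a statement about one-parameter
families. For a map $f$ of the form \eqref{eq:family} and a constant
$\kappa>0$, put
\[
f_\tau(x,y)=f(x,y)+\kappa\tau\,\bigl(-(1-x^2)y,\ (1-y^2)x\bigr).
\]
We allow $A,B$ to be real functions of class $C^5$ on $\Sq$, and we use the
$C^5$ topology on the pair $(A,B)$. For polynomial $f$, an orbit is called
\emph{stable} if each of its points has a neighborhood in $\CC^2$ whose
iterates are uniformly bounded and have diameters tending to $0$.

\begin{prop}\label{p:line}
There are a non-empty open set $\cU$ of maps \eqref{eq:family} and constants
$\kappa,t>0$ with the following property. For every polynomial map $f$ of
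the form \eqref{eq:family} and every point $\bx$, the set
\[
\{\tau\in\R\mid f_\tau\in\cU,\ \bx\in\cB(f_\tau),\
\text{the orbit of $\bx$ under $f_\tau$ is not stable}\}
\]
has Hausdorff dimension at most $1-t$.
\end{prop}

We first describe the dynamics along the sides. Number the vertices $P_i$,
$i\in\Z/4$, counterclockwise from $P_0=(-1,-1)$. At $P_0$ we use the
coordinates $(u,v)=(1+y,1+x)$, and we carry them to the other vertices by
rotation. In the coordinates at $P_i$, the side $[P_i,P_{i+1}]$ lies in
$\{u=0\}$, and the coordinates at $P_{i+1}$ are $(2-v,u)$. Along this side,
\[
f(u,v)=\bigl(h_i(v)u+O(u^2),\ g_i(v)+O(u)\bigr),\qquad 0\le v\le2.
\]
The multipliers at $P_i$ are $\lambda_i=h_i(0)=g_{i-1}'(2)$ and
$\mu_i=g_i'(0)=h_{i-1}(2)$.

\begin{definition}
We say that $f$ has a \emph{dissipative cycle} if, for every $i$,
\[
0<\lambda_i<1<\mu_i,\qquad \lambda_i\mu_i<1,\qquad
h_i>0\text{ on }[0,2],\qquad v<g_i(v)<2\text{ on }(0,2).
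\]
In this case we put $\alpha_i=-\ln\lambda_i/\ln\mu_{i+1}$.
\end{definition}

This is an open condition. Assume that it holds. For $0<v\le2$ and $Y\ge0$,
define the Koenigs maps and the normalized products of transverse
multipliers
\begin{align*}
\phi_i(v)&=\lim_{n\to\infty}\lambda_{i+1}^{-n}\bigl(2-g_i^n(v)\bigr),&
\pi_i^+(v)&=\prod_{n\ge0}\frac{h_i(g_i^n(v))}{\mu_{i+1}},\\
\psi_i(Y)&=\lim_{n\to\infty}g_i^n(\mu_i^{-n}Y),&
\pi_i^-(Y)&=\prod_{n\ge1}\frac{h_i(\psi_i(\mu_i^{-n}Y))}{\lambda_i}.
\end{align*}
The \emph{transition functions} are defined for $V\in\R$ by
\[
E_i(V)=\frac{\ln\phi_i(\psi_i(\mu_i^V))}{\ln\lambda_{i+1}},\qquad
H_i(V)=\frac{\ln\bigl[\pi_i^-(\mu_i^V)\,\pi_i^+(\psi_i(\mu_i^V))\bigr]}
{\ln\mu_{i+1}}.
\]
They satisfy $E_i(V+1)=E_i(V)+1$ and $H_i(V+1)=H_i(V)+1+\alpha_i$.

Put $\delta=10^{-3}$ and $\cG=[\delta,1-\delta]+\Z$. Fix a smooth
non-decreasing function $E_*$ with $E_*(V+1)=E_*(V)+1$, equal to the
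identity near $0$ and to $\frac12$ on $[\delta,1-\delta]$.

\begin{lemma}\label{l:model}\leavevmode
\begin{enumerate}[(a)]
\item The functions $E_i,H_i\in C^3[0,1]$ depend continuously on $f$.
\item For every $\alpha>1$, there is a smooth map $f_*$ with a dissipative
cycle such that $\lambda_i=2^{-\alpha}$, $\mu_i=2$, $E_i=E_*$ and
$H_i=(1+\alpha)E_*$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\phi_i(v)=(2-v)\prod_{n\ge0}\chi(g_i^n(v))$, where
$\chi(v)=\frac{2-g_i(v)}{\lambda_{i+1}(2-v)}$ is positive, of class $C^4$,
and equal to $1$ at $v=2$. The iterates $g_i^n$ tend to $2$ geometrically in
$C^3$ on compact subsets of $(0,2]$, uniformly for nearby maps. Hence the
logarithms of the products defining $\phi_i$ and $\pi_i^+$ converge in
$C^3$, locally uniformly in $f$. Each term depends continuously on $f$. The
same argument for the local inverse of $g_i$ at $0$ applies to $\psi_i^{-1}$
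and $\pi_i^-$ near $0$. Finitely many iterates of $g_i$ then reach the
required range.

(b) Choose an increasing diffeomorphism $\omega\colon(0,2)\to\R$ equal to
$\log_2v$ near $0$ and to $-\frac1\alpha\log_2(2-v)$ near $2$. Let
$\tilde E$ be equal to $E_*$ on $[0,1]$ and to the identity elsewhere.
Choose a smooth function $\Theta$ with $\Theta(V)=-\alpha V$ for $V\le2$ and
$\Theta(V)=V$ for $V\ge3$. On every side, take
\[
g(v)=\omega^{-1}\bigl(\tilde E(\omega(v))+1\bigr),\qquad
\log_2h(v)=\Theta(\omega(v)+1)-\Theta(\omega(v)).
\]
Near the endpoints, $g$ is affine and $h$ is constant, with the required
multipliers. Let $V\in[0,1]$ and $v=\omega^{-1}(V)$. Then $\psi(2^V)=v$,
$\pi^-(2^V)=1$, and $\omega(g^n(v))=E_*(V)+n$ for $n\ge1$. Thus
$E=E_*$. Moreover, $h(v)=2^{-\alpha}$, and the remaining factors of
$\pi^+(v)$ telescope. For large $n$,
\[
H(V)=-\alpha+\Theta(E_*(V)+n)-\Theta(E_*(V)+1)-n=(1+\alpha)E_*(V).
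\]

On the bottom side, these data amount to $A=\frac{g(v)-v}{v(2-v)}$ and
$B=\frac{h(v)-1}2$, and the other sides are obtained by rotation. The values
agree at the vertices, because the multipliers do. To extend $A$ and $B$
smoothly to $\Sq$, add their linear interpolations in $x$ and in $y$, and
subtract the bilinear interpolation of the values at the vertices.
\end{proof}

We now define $\cU$. Let $K$ exceed twice the supremum of the first three
derivatives of $E_*$ in absolute value. In this section, $C,C_0,C_1,\dots$
denote constants that \emph{depend only on $E_*$ and $K$}. We fix a number
$\alpha$ that is large compared with these constants, as required in Lemmas
\ref{l:cut} and \ref{l:resets}, and we put
\[
L=(K+3)\alpha,\qquad \eta=(2L)^{-31}.
\]
Passing from $f$ to $f_\tau$ replaces $(\lambda_i,\mu_i)$ by
$(\lambda_i-2\kappa\tau,\mu_i+2\kappa\tau)$. At $f_*$ this gives
$\partial_\tau\alpha_i=\frac{2\kappa}{\ln2}(2^\alpha-\frac\alpha2)>0$, and
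we choose $\kappa$ so that this equals $1$. By Lemma \ref{l:model}, $f_*$
has an open neighborhood $\cU$ in which every map has a dissipative cycle
and satisfies
\begin{gather}
|\alpha_i-\alpha|\le1,\qquad \tfrac12\le\partial_\tau\alpha_i\le2,\qquad
|E_i(V)-V|\le1,\label{eq:U1}\\
|E_i^{(j)}|\le K,\quad |H_i^{(j)}|\le K\alpha\quad(j=1,2,3),\label{eq:U2}\\
|E_i'|\le\eta,\quad |H_i'|\le\eta\quad\text{on }\cG.\label{eq:U3}
\end{gather}

The next lemma computes the return map. Its constants, including the
implicit ones, may depend on $f$. The quantities
$\lambda_i,\mu_i,\alpha_i,E_i,H_i$ in it are those of $f_\tau$.

\begin{lemma}\label{l:return}
Let $f\in\cU$ be polynomial. There are integers $\ell,N$, constants $r,c>0$,
and holomorphic coordinates $(X,Y)$ near each $P_i$, depending
holomorphically on $\tau$ for $|\tau|<r$, with the following properties.
Write $X=\lambda_i^U$ and $Y=\mu_i^V$, and put
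\[
\cR=[N-\ell-2,\,N-\ell+4]\times[-\ell,\,-\ell+2].
\]
\begin{enumerate}[(a)]
\item Let $m$ be a large integer, and let $(U,V+m)$ lie in the complex
$r$-neighborhood of $\cR$. Then $f_\tau^{m+N}$ sends the point $(U,V)$ at
$P_i$ to the point $(U',V')$ at $P_{i+1}$ given by
\begin{equation}\label{eq:return}
\begin{aligned}
U'&=E_i(V+m)+N+O(e^{-cm}),\\
V'&=H_i(V+m)-\alpha_i\cdot(U+m)+N+O(e^{-cm}).
\end{aligned}
\end{equation}
The errors are holomorphic in $(\tau,U,V)$, and their derivatives of order
at most $3$ are also $O(e^{-cm})$. The intermediate iterates stay in a fixed
bounded set. For real $(\tau,U,V)$, they lie in the interior of $\Sq$,
within $O(e^{-cm})$ of $\partial\Sq$.
\item Given $m_0$, every interior point of $\Sq$ close enough to
$\partial\Sq$ belongs to $\cB(f)$. It has an iterate under $f$ for which
$(U,V+m)$ lies in the interior of $\cR$ for some $m\ge m_0$.
\end{enumerate}
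\end{lemma}

\begin{proof}
(a) Since $f_\tau$ is polynomial, the functions $\phi_i,\psi_i,\pi_i^\pm$
extend holomorphically in their variable and in $\tau$. Near $P_i$, put
\[
X=\frac{\phi_{i-1}(2-u)}{\pi_i^-(\psi_i^{-1}(v))},\qquad
Y=\psi_i^{-1}(v)\,\pi_{i-1}^+(2-u).
\]
Then $X/u$ and $Y/v$ are holomorphic and equal to $1$ at $P_i$. By the
definitions of these functions, $(X\circ f_\tau)/(\lambda_iX)$ and
$(Y\circ f_\tau)/(\mu_iY)$ equal $1$ on both axes. Hence
\begin{equation}\label{eq:normal}
X\circ f_\tau=\lambda_iX\bigl(1+O(XY)\bigr),\qquad
Y\circ f_\tau=\mu_iY\bigl(1+O(XY)\bigr).
\end{equation}

Choose $\ell$ so large that the segment $X=0$, $-\ell\le V\le-\ell+2$ lies
well inside the chart at $P_i$. Then choose $N$ so large that $f^N$ sends
this segment well inside the chart at $P_{i+1}$, and that the segment $Y=0$,
$U\ge N-\ell-2$ lies well inside each chart. Near the first segment,
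$f_\tau^N$ takes the form $(X,Y)\mapsto(X',Y')$, where $X'$ and $Y'/X$ are
holomorphic and do not vanish. Evaluating them at $X=0$, we get
\begin{align*}
X'&=\lambda_{i+1}^N\,\phi_i(\psi_i(Y))\,\bigl(1+O(X)\bigr),\\
Y'&=\mu_{i+1}^N\,X\,\pi_i^-(Y)\,\pi_i^+(\psi_i(Y))\,\bigl(1+O(X)\bigr).
\end{align*}
In logarithmic coordinates, this reads
\begin{equation}\label{eq:side}
(U,V)\longmapsto\bigl(E_i(V)+N,\ H_i(V)-\alpha_iU+N\bigr)+O(X).
\end{equation}

Now start with $(U,V+m)$ near $\cR$. Then $XY=O(|\mu_i|^{-m})$. Since
$|\lambda_i\mu_i|<1$, induction using \eqref{eq:normal} shows that this
bound persists for $m$ steps and that the orbit stays in the chart. So
$f_\tau^m$ sends $(U,V)$ to $(U+m,V+m)+O(m|\mu_i|^{-m})$. At that time
$X=O(|\lambda_i|^m)$, and \eqref{eq:side} gives \eqref{eq:return}. The
bounds on derivatives follow from Cauchy's estimates after we decrease $r$.
The claims on the intermediate iterates follow from the bounds on $XY$ and
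$X$, and from $h_i>0$.

(b) Every orbit in $\partial\Sq$ tends to a vertex. So an interior point
close to $\partial\Sq$ has an iterate close to a vertex, and its orbit stays
in the interior until then. By \eqref{eq:normal}, $X$ then decreases while
$V$ increases by about $1$ at each step, until $V\in[-\ell,-\ell+2]$. By
\eqref{eq:side} and \eqref{eq:U1}, after $N$ more steps $(U,V+m)$ lies in
the interior of $\cR$ for some large $m$. By \eqref{eq:return}, the same
holds at every later vertex, with $m'=\alpha_im+O(1)$. Hence the orbit tends
to $\partial\Sq$.
\end{proof}

We turn to the dependence on the parameter. For a function $G$ on a compact
interval $J$, put
\[
\|G\|_J=\max_{j=1,2,3}|J|^j\sup_J|G^{(j)}|.
\]
The oscillation of $G$ on $J$ is at most $\|G\|_J$. If $J'\subseteq J$, then
$\|G\|_{J'}\le\frac{|J'|}{|J|}\|G\|_J$.

\begin{lemma}\label{l:equi}
There is an absolute constant $\Lambda_0\ge1$ with the following property.
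If $|J|^3|G'''|\le1$ on $J$ and $\|G\|_J>\Lambda_0$, then the set
$\{\tau\in J\mid\dist(G(\tau),\Z)<2\delta\}$ has measure at most $|J|/100$.
\end{lemma}

\begin{proof}
We may take $J=[0,1]$. Suppose that there are counterexamples $G_n$ with
$\Lambda_n=\|G_n\|_J\to\infty$. After extraction, $G_n'/\Lambda_n$ converges
in $C^1$ to a non-zero affine function. Remove an open interval of length
$\delta$ around its zero, if it has one. On what remains, $|G_n'|$ is at
least a fixed multiple of $\Lambda_n$, and $|G_n''|\le\Lambda_n$. The points
where $G_n\in\Z$ therefore cut it into intervals of length $O(1/\Lambda_n)$,
on each of which $G_n'$ is constant up to a factor $1+o(1)$. So the measure
in question is at most $5\delta+o(1)<1/100$, a contradiction.
\end{proof}

Fix a polynomial $f\in\cU$ and a point $\bx$. Fix also an integer $m_0$,
large in terms of $f$.

\begin{definition}
A \emph{piece} is a compact interval $J\subseteq(-r/2,r/2)$, together with
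integers $i$, $n$ and $m\ge m_0$, such that the following holds. For
$\tau\in J$, we have $f_\tau\in\cU$, the point $f_\tau^n(\bx)$ has real
coordinates $(U(\tau),V(\tau))$ at $P_i$, and
\[
(U,V+m)\in\cR,\qquad \|U\|_J\le\delta,\qquad \|V\|_J\le\delta,\qquad
s(J):=m|J|\le\alpha^3.
\]
The piece is \emph{good} if $V(J)\subseteq\cG$.
\end{definition}

Up to a factor $2$, the number $s(J)$ is the variation over $J$ of the term
$\alpha_im$ in \eqref{eq:return}. This term is what spreads out the next
phase. The other terms may cancel it, and the next lemma limits the effect
of such cancellations.

\begin{lemma}\label{l:cut}
Every piece $J$ can be cut into finitely many pieces $J'$, its
\emph{children}, with $(i',n')=(i+1,n+m+N)$. Some children are labelled
\emph{long}. With $S=|J|/|J'|$, the following properties hold.
\begin{enumerate}[(a)]
\item We have $\alpha/2\le m'/m\le2\alpha$ and $s(J')\le C\alpha^2$.
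\item We have $S\le C(s(J)+\alpha)$. If $J'$ is not long, then
$S\le C\alpha^{1/3}$.
\item The children that are long but not good have total length at most
$|J|/100$.
\item If $S>C_1\alpha$, then $J'$ is long. If moreover $J'$ is good, then
all children of $J'$ are long.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $s=s(J)$. Let $\hat U(\tau),\hat V(\tau)$ be the next coordinates,
given by \eqref{eq:return}. We estimate their derivatives by the chain rule.
We have $|J|\le\alpha^3/m_0$. So, when $m_0$ is large, the following
contributions to $\|\cdot\|_J$ are as small as we wish: the error terms, the
explicit dependence of $E_i$, $H_i$ and $\alpha_iU$ on $\tau$, and the
second and third derivatives of $\alpha_im$. By \eqref{eq:U1} and
\eqref{eq:U2}, we get
\begin{equation}\label{eq:speed}
\|\hat U\|_J\le C_0,\qquad
\tfrac s2-C_0\alpha\le|J|\,|\hat V'|\le2s+C_0\alpha,\qquad
|J|^j|\hat V^{(j)}|\le C_0\alpha\quad(j=2,3),
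\end{equation}
where primes on $\hat V$ are derivatives in $\tau$. If $J$ is good,
\eqref{eq:U3} improves the lower bound to
\begin{equation}\label{eq:goodspeed}
|J|\,|\hat V'|\ge\tfrac s2-2\alpha\|U\|_J-1.
\end{equation}

Cut $J$ into $\nu=\lceil(C_0\alpha)^{1/3}\rceil$ equal intervals $J^*$. On
each of them, $|J^*|^3|\hat V'''|\le1$. Put $\Lambda=\|\hat V\|_{J^*}$, and
cut $J^*$ into $\lceil\max(\Lambda,\Lambda_0)/\delta\rceil$ equal intervals.
These are the children. They are labelled long if $\Lambda>\Lambda_0$.

On a child, $\|\hat V\|_{J'}\le\delta$ and
$\|\hat U\|_{J'}\le C_0/S\le\delta$, since $\alpha$ is large. By
\eqref{eq:U1}, there is thus an integer $m'=\alpha_im+O(1)$ with
$(\hat U,\hat V+m')\in\cR$ on $J'$. This gives the first part of (a). Hence
\[
\frac{\alpha s}{2S}\le s(J')\le\frac{2\alpha s}{S}.
\]
If $s\ge4C_0\alpha$, then $S\ge\nu\Lambda\ge s/4$ by \eqref{eq:speed}, so
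$s(J')\le8\alpha$. Otherwise $s(J')\le8C_0\alpha^2$. This proves (a), and
shows that the children are pieces.

By \eqref{eq:speed}, $\nu\Lambda\le2s+C_0\alpha$. So $S\le C_2(s+\alpha)$,
and (b) follows. A child that is not good is contained in
$\{\dist(\hat V,\Z)<2\delta\}$. So (c) follows from Lemma \ref{l:equi}.

For (d), take $C_1=2C_2$. If $S>C_1\alpha$, then $J'$ is long by (b).
Moreover $s>\alpha$, so $S\le C_1s$. Therefore
\[
s(J')\ge\frac{\alpha}{2C_1},\qquad
\|\hat U\|_{J'}\le\frac{C_0}{C_1\alpha}.
\]
If $J'$ is good, we apply \eqref{eq:goodspeed} to $J'$. Each of its $\nu$
subintervals has
\[
\Lambda\ge\frac1\nu\Bigl(\frac{\alpha}{4C_1}-\frac{2C_0}{C_1}-1\Bigr),
\]
which exceeds $\Lambda_0$ because $\alpha$ is large.
\end{proof}

Let $J_0$ be a piece with $s(J_0)\le1$. Every $\tau\in J_0$ outside a
countable set lies in a unique chain $J_0\supset J_1\supset\cdots$ of
successive children. We call $j$ a \emph{reset} if $J_j$ and $J_{j+1}$ are
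both good. Let $R_k(\tau)$ be the number of resets $j\in[1,k]$.

\begin{lemma}\label{l:resets}
There is $t>0$, depending only on $\alpha$ and the constants above, with the
following property. For all $\tau\in J_0$ outside a set of Hausdorff
dimension at most $1-t$, we have $R_k(\tau)\ge k/15$ for all large $k$.
\end{lemma}

\begin{proof}
Call $j\ge1$ \emph{faulty} if $J_j$ is long but not good. Let $Q_k(\tau)$ be
the number of faulty indices $j\le k$. Put $S_j=|J_{j-1}|/|J_j|$. By Lemma
\ref{l:cut}(a) and (b), $S_j\le C\alpha^2$.

We first bound $Q_k$. By Lemma \ref{l:cut}(c) and induction,
$\int_{J_0}2^{Q_k}\,d\tau\le1.01^k|J_0|$. So the pieces $J_k$ on which
$Q_k>k/50$ have total length at most
\[
(1.01\cdot2^{-1/50})^k|J_0|\le0.997^k|J_0|.
\]
Each has length at least $(C\alpha^2)^{-k}|J_0|$. The sum of $|J_k|^{1-t}$
over these pieces is therefore at most
$0.997^k(C\alpha^2)^{tk}|J_0|^{1-t}$. For small $t$, this is summable in
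$k$. Hence, outside a set of dimension at most $1-t$, we have $Q_k\le k/50$
for all large $k$.

The rest of the argument holds for each $\tau$ separately. Call $j$
\emph{ordinary} if $j$ is not a reset and neither $j$ nor $j+1$ is faulty.
In this case $J_j$ and $J_{j+1}$ are not both long. Also $S_j\le C_1\alpha$:
otherwise, by Lemma \ref{l:cut}(d), $J_j$ would be long, hence good, and
then $J_{j+1}$ would be long. So if $j$ and $j+1$ are both ordinary, Lemma
\ref{l:cut}(b) gives $S_jS_{j+1}\le C\alpha^{4/3}$. The remaining indices
$j\le k$ number at most $2R_k+3Q_k+O(1)$, and for them
$S_jS_{j+1}\le C\alpha^4$.

On the other hand, the pieces must shrink. By Lemma \ref{l:cut}(a),
$|J_k|\le\alpha^3(\alpha/2)^{-k}$. Comparing the two estimates for
$\prod_{j\le k}S_jS_{j+1}$, we obtain
\[
(\alpha/2)^{2k}\le C^k\,\alpha^{\frac43k+\frac83(2R_k+3Q_k)+O(1)},
\]
where $O(1)$ is independent of $k$. Since $\alpha$ is large, we may assume
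that $4C\le\alpha^{2/15}$. Then $2R_k+3Q_k\ge k/5-O(1)$. If $Q_k\le k/50$,
this gives $R_k\ge0.07k-O(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:line}]
The claim is local in $\tau$. So we may assume that $f\in\cU$ and
$\bx\in\cB(f)$, and work near $\tau=0$. By Lemma \ref{l:return}(b), a small
enough interval $J_0$ centered at $0$ is a piece with $s(J_0)\le1$. Fix
$\tau\in J_0$ such that $R_k(\tau)\ge k/15$ for all large $k$. By Lemma
\ref{l:resets}, it suffices to show that the orbit of $\bx$ under $f_\tau$
is stable.

Let $Z_j=(U_j,V_j)$ be the coordinates of the orbit attached to the piece
$J_j$. Let $F_j$ be the corresponding map \eqref{eq:return}, so that
$F_j(Z_j)=Z_{j+1}$. It is holomorphic on a complex ball of fixed radius
about $Z_j$, its second derivatives are bounded independently of $j$, and
\[
DF_j(Z_j)=
\begin{pmatrix}0&E_i'(V_j)\\-\alpha_i&H_i'(V_j)\end{pmatrix}+O(e^{-cm_0}).
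\]
We use the supremum norm on $\CC^2$. Since $m_0$ is large, there is $r'>0$
such that $\|DF_j\|\le L$ on the complex ball $B(Z_j,r')$ for all $j$. By
\eqref{eq:U3}, we can also arrange that on this ball
\[
\Bigl\|DF_j-\begin{pmatrix}0&0\\-\alpha_i&0\end{pmatrix}\Bigr\|\le3\eta
\qquad\text{whenever $J_j$ is good.}
\]
The product of two matrices of the displayed form is zero. So if $j$ is a
reset, then at any points of the two balls we have
\[
\|DF_{j+1}\cdot DF_j\|\le6L\eta+9\eta^2\le L^2(2L)^{-30}.
\]

Fix $j_0$. The interval $[j_0,j_0+k)$ contains at least $k/30-O(1)$ disjoint
pairs $\{j,j+1\}$ with $j$ a reset. Hence there is $M\ge1$ such that
\[
\|D(F_{j_0+k-1}\circ\dots\circ F_{j_0})\|\le M\,L^k(2L)^{-k}=M2^{-k}
\]
at every point whose orbit has stayed in the balls $B(Z_j,r')$. By induction
on $k$, the $k$-th image of $B(Z_{j_0},r'/M)$ is contained in
$B(Z_{j_0+k},2^{-k}r')$.

The intermediate iterates of $f_\tau$ are uniformly bounded holomorphic
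functions of $(U,V)$ by Lemma \ref{l:return}(a). They are therefore
uniformly Lipschitz on these balls, if $r'$ is small. So the point with
coordinates $Z_{j_0}$ has a neighborhood in $\CC^2$ whose iterates are
bounded and shrink. The same holds for its preimages. As $j_0$ is arbitrary,
the orbit is stable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Put $\cU_d=\cU\cap\cP_d$. This set is open. It is non-empty for large $d$,
because polynomials are dense in $C^5(\Sq)$. Part (1) follows from Lemma
\ref{l:return}(b).

The set of pairs $(f,\bx)$ with $f\in\cU_d$, $\bx\in\cB(f)$ and an orbit
that is not stable is a Borel set. By Proposition \ref{p:line}, it has
measure zero on each line $\tau\mapsto(f_\tau,\bx)$. By Fubini's theorem,
for almost every $f\in\cU_d$, almost every $\bx\in\cB(f)$ has a stable
orbit.

Fix such a pair. Every point $f^j(\bx)$ lies in the Fatou set. By the
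identity theorem, all limit maps on its Fatou component are constant and
finite. Suppose that $f^j(\bx)$ and $f^{j+p}(\bx)$ lie in the same component
for some $p\ge1$. Then $f^n(\bx)-f^{n+p}(\bx)\to0$, so every accumulation
point of the orbit is periodic. But the orbit contains points with $U$
bounded and $V\to-\infty$. These accumulate at an interior point of a side,
and such a point is not periodic. So the components of the points $f^j(\bx)$
are pairwise distinct.
\end{proof}

\section{The case of skew-products}\label{s:skew}

In this section, $f=(p,q)$ is a polynomial map of the form \eqref{eq:skew},
and the leading coefficient of $q$ in $w$ is constant. We write
$(z_n,w_n)=f^n(z,w)$ and $q_0=q(0,\cdot)$. For $z$ in a bounded set, the
maps $q(z,\cdot)$ have a common escape radius. So if the $z_n$ are bounded
and $w_n$ is bounded along a subsequence of times, then $w_n$ is bounded.

Let $\cB_p$ and $\cB_{q_0}$ be the parabolic basins of $0$, and let $\phi_p$
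and $\phi$ be their attracting Fatou coordinates. Both map onto $\CC$. Let
$\psi\colon\CC\to\CC$ be the repelling Fatou parametrization of $q_0$. It is
univalent on a left half-plane $\HH$, and it omits at most one value, which
is then a superattracting fixed point. We refer to \cite{Milnor} and to the
appendix of \cite{ABDPR} for these facts. The map $\cE=\phi\circ\psi$
satisfies $\cE(W+1)=\cE(W)+1$. We use the following result.

\begin{theorem}[{\cite[Main Theorem]{ABT}}]\label{t:lavaurs}
There is a constant $\Gamma$, depending on $f$, such that for every
admissible sequence,
\[
f^{n_{k+1}-n_k}(p^{n_k}(z),w)=
\Bigl(0,\ \psi\bigl(\alpha\phi(w)+(1-\alpha)\phi_p(z)+\Gamma+\sigma_k\bigr)
\Bigr)+o(1)
\]
locally uniformly on $\cB_p\times\cB_{q_0}$.
\end{theorem}

Theorem \ref{t:cycle} will follow from the next statement.

\begin{prop}\label{p:near}
Let $(\bar\sigma_k)$ be a periodic real sequence. There is $\epsilon>0$ with
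the following property. If some admissible sequence and some $\gamma\in\R$
satisfy $|\sigma_k-\bar\sigma_k-\gamma|<\epsilon$ for all large $k$, then
$f$ has a wandering domain.
\end{prop}

The proof places an attracting cycle in a very small polynomial-like family,
in the sense of Douady and Hubbard \cite{DH}. We need inverse branches of
$\phi$ with small images. Let $\mathcal V$ be the set of numbers
$\phi(\omega)+j$, where $j\in\Z$ and $\omega\in\cB_{q_0}$ is a critical
point of $q_0$. It is closed and discrete. Let $\mathcal J$ be the Julia set
of $q_0$.

\begin{lemma}\label{l:islands}
Let $\Delta$ be a disc disjoint from $\mathcal V$, and let
$w_*\in\mathcal J$. There is a sequence of holomorphic branches of
$\phi^{-1}$ on $\Delta$ that converges locally uniformly to $w_*$.
\end{lemma}

\begin{proof}
For large $n$, the disc $\Delta+n$ corresponds under $\phi$ to a simply
connected subset $\Delta_n$ of the attracting petal. It contains no
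postcritical point, and it tends to $0$. Every neighborhood of $w_*$ covers
a fixed neighborhood of $0$ under all large iterates of $q_0$. So there are
inverse branches of $q_0^n$ on $\Delta_n$ that give branches of $\phi^{-1}$
on $\Delta$ whose values at the center tend to $w_*$. Any limit of these
branches maps into the filled Julia set and takes a value on its boundary.
It is therefore constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:near}]
Let $\ell\ge2$ be a period of $(\bar\sigma_k)$. Indices $j$ are taken modulo
$\ell$. Put
\[
G_{j,c}(W)=\alpha\cE(W)+c+\bar\sigma_j,\qquad
c(z)=(1-\alpha)\phi_p(z)+\Gamma+\gamma.
\]

We first construct an attracting cycle. The basin $\cB_{q_0}$ contains a
critical point of $q_0$, so $\cE$ has a critical point $W_0$. By periodicity
we may take $W_0\in\HH$. For $W_1,\dots,W_{\ell-1}$ in the uncountable set
$\HH\cap\psi^{-1}(\mathcal J)$, put
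\[
c_*=W_1-\alpha\cE(W_0)-\bar\sigma_0,\qquad
\zeta_j=(W_{j+1}-c_*-\bar\sigma_j)/\alpha\quad(1\le j<\ell).
\]
Choosing $W_1$ first and then the others, we can arrange that no $\zeta_j$
lies in $\mathcal V$. We then choose the following data in order.
\begin{itemize}
\item A radius $\rho>0$ such that the discs $D(\zeta_j,2\rho)$ avoid
$\mathcal V$ and the discs $D(W_j,3\alpha\rho)$ lie in $\HH$.
\item A closed disc $R_0\subseteq D(W_0,\rho/4)$ centered at $W_0$, on which
$\cE$ is defined and $|\cE-\cE(W_0)|\le\rho$, and in which $\cE'$ and
$\cE-\cE(W_0)$ vanish only at $W_0$.
\item A radius $r>0$ with $r\le\rho/4$ and $2r<\alpha-1$, such that
$\alpha|\cE-\cE(W_0)|\ge3r$ on $\partial R_0$. Let $e>0$ be the minimum of
$|\cE'|$ on the part of $R_0$ where $\alpha|\cE-\cE(W_0)|\ge r/2$.
\item For $1\le j<\ell$, the image $R_j$ of $\overline D(\zeta_j,\rho)$
under a branch of $\cE^{-1}$, such that $R_j\subseteq D(W_j,r/4)$ and
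$|\cE'|\ge\max(1,4/e)$ on $R_j$. This is possible by Lemma \ref{l:islands}.
\end{itemize}
For $|c-c_*|\le r$, the map $G_{j,c}$ sends $R_j$ into
$D(W_{j+1},2\alpha\rho)$, and the choices give two further properties.
\begin{enumerate}[(i)]
\item The set $G_{j,c}(\partial R_j)$ is at distance at least $r$ from
$R_{j+1}$.
\item If $|c-c_*|=r$, $W\in R_0$ and $\dist(G_{0,c}(W),R_1)\le r/4$, then
$|\cE'(W)|\ge e$.
\end{enumerate}
Pull $W_0$ back through $R_{\ell-1},\dots,R_1$. This gives a holomorphic
function $y(c)\in R_1$, with $|y(c)-W_1|\le r/4$. By Rouch\'e's theorem, the
equation $c-c_*=y(c)-W_1$ has a solution $c_0$ with $|c_0-c_*|<r$. For
$c=c_0$, the point $W_0$ is a superattracting fixed point of
$G_{\ell-1,c}\circ\dots\circ G_{0,c}$. So there are open discs
$T_j\subseteq R_j$ with $G_{j,c_0}(\overline{T_j})\subseteq T_{j+1}$. Choose
$\epsilon\le r/8$ so small that these inclusions persist for all maps within
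$3\epsilon$ of $G_{j,c_0}$. Note that $\epsilon$ does not depend on
$\gamma$.

Let $z$ lie in a compact subset of $\cB_p$ on which $|c(z)-c_*|\le r$. By
Theorem \ref{t:lavaurs}, for large $k$ the map $w_{n_k}\mapsto w_{n_{k+1}}$,
read in the coordinate $W\in\HH$, is within $2\epsilon$ of $G_{k,c(z)}$ on
$R_k$. Its derivative is $\alpha\cE'+o(1)$. Call $(z,w)$ \emph{trapped} if
$z\in\cB_p$, $|c(z)-c_0|<\min(\epsilon,r/2)$, and $w_{n_k}\in\psi(T_k)$ for
all large $k$. Since $|c_0-c_*|\le r/4$, trapped points form an open set on
which the iterates are locally bounded. This set is non-empty, because
$\phi_p$ and the fiber maps are surjective. The image of a trapped point is
trapped for the sequence $(n_k-1)$ and the constant $\gamma+\alpha-1$. So it
suffices to prove that the Fatou component $\Omega$ of a trapped point $\bx$
is not periodic.

Suppose that $f^m(\bx)\in\Omega$ with $m\ge1$. The domain $\Omega$ projects
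into $\cB_p$, and $c\circ p^m=c+(1-\alpha)m$. Since $2r<\alpha-1$, there is
a path in $\Omega$ along which $|c-c_*|\le r$, going from $\bx$ to a point
$\bx_1$ where $|c-c_*|=r$. Moving the $w$-coordinate of $\bx_1$ slightly, we
may assume that $\partial w_n/\partial w\ne0$ at $\bx_1$ for all $n$.

Fix a large $k_0$, and consider the points of the path at which
$w_{n_k}\in\psi(R_k)$ for all $k\ge k_0$. They form a closed set containing
$\bx$. At such points, by (i), $\psi^{-1}(w_{n_k})$ stays at a definite
distance from $\partial R_k$. Since the iterates are equicontinuous along
the path, the set is also open. So it contains $\bx_1$. By (ii) and the
choice of the $R_j$, the derivative $\partial w_{n_k}/\partial w$ at $\bx_1$
then grows exponentially in $k$. This contradicts normality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cycle}]
Case (1) is immediate from Proposition \ref{p:near}. In case (2), for every
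$\epsilon'>0$ there is $\xi>0$ such that $\xi\alpha^k$ is within $\epsilon'$
of an integer $N_k$ for all $k$. This is due to Salem \cite{Salem}: take for
$\xi$ a high power of a Pisot number generating $\Q(\alpha)$, and let $N_k$
be the trace of $\xi\alpha^k$. As in \cite[Section 10]{ABT}, put
$n_k=N_k-\lfloor k\theta\rfloor$ for large $k$. Since
$\beta\ln n_k=(\alpha-1)k\theta+\beta\ln\xi+o(1)$, we get
\[
\bigl|\sigma_k-\bigl(\{(k+1)\theta\}-\alpha\{k\theta\}\bigr)
+\theta+\beta\ln\xi\bigr|\le(1+\alpha)\epsilon'+o(1).
\]
The sequence $\bar\sigma_k=\{(k+1)\theta\}-\alpha\{k\theta\}$ is periodic
and does not depend on $\epsilon'$. So Proposition \ref{p:near} applies for
small $\epsilon'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dim}]
Let $A$ be a large multiple of $3$, and put $I=[A,2A]$. We first construct
$q_0$. The repelling parametrization $\psi_*$ of $q_*(w)=w+w^2$ maps $\R$
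increasingly onto $(0,\infty)$. Take $x_0$ very negative, and put
\[
\Sigma=[x_0-\tfrac14,x_0+\tfrac14],\qquad \rho=\psi_*(x_0-\tfrac12),\qquad
D=\overline D(0,\rho).
\]
Let $\Sigma'$ be the closed complex $s$-neighborhood of $\Sigma$. For small
$s$, the sets $\psi_*(\Sigma'-j)$, $j\ge1$, lie in the interior of $D$, and
$\psi_*(\Sigma')$ lies in the interior of a closed Jordan domain $D'$
disjoint from $D$. Fix disjoint bounded open neighborhoods $O$ of $D$ and
$O'$ of $D'$.

By Runge's theorem, there is a polynomial $Q=w+w^2+O(w^4)$ as close as we
wish to $q_*$ on $D$ and to the constant $-\rho/2$ on $D'$. By Hilbert's
lemniscate theorem \cite[Section 5.5]{Ransford}, there is a polynomial $P$
with $|P|<1$ on $D\cup D'$ and $|P|\ge2$ outside $O\cup O'$. For large $M$,
the polynomial $q_0=Q+w^4P^M$ has the same approximation properties, and its
filled Julia set is contained in $O\cup O'$.

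Fatou coordinates depend continuously on the germ. So, if the approximation
is good enough, we have $\psi(\Sigma')\subseteq D'\cap\cB_{q_0}$, and the
sets $q_0^m(\psi(\Sigma'))$ lie in $D$ for all $m\ge1$. Moreover, there is a
constant $v$ with $|\cE-v|\le s/(8A)$ on $\Sigma'$.

Now let $\alpha\in I$, and suppose that some admissible sequence has
$|\sigma_k|\le\frac14$ for all $k$. Consider a small open set of $z\in\cB_p$
on which $(1-\alpha)\phi_p(z)+\Gamma$ is within $s/4$ of $x_0-\alpha v$. By
Theorem \ref{t:lavaurs}, for such $z$ and large $k$, the condition
$w_{n_k}\in\psi(\Sigma')$ implies $w_{n_{k+1}}\in\psi(\Sigma')$. So this
condition holds for all large $k$ on a non-empty open set, which lies in the
Fatou set together with its forward images. Let $\bx$ be a point of this
open set. Suppose that $f^j(\bx)$ and $f^{j+m}(\bx)$ lie in the same
component, with $m\ge1$. Let $(0,g)$ be a limit of $f^{n_k-j}$ on that
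component. The image of $g$ is a connected subset of the filled Julia set of
$q_0$. It contains $g(f^j(\bx))\in\psi(\Sigma')\subseteq O'$, and also the
image of this point under $q_0^m$, which lies in $O$. This is impossible. So
$f$ has a wandering domain.

It remains to count the exponents. The condition
$|n_{k+1}-\alpha n_k-\beta\ln n_k|\le\frac14$ defines an interval of values
of $\alpha$ of length $1/(2n_k)$. Any subinterval of $I$ contains such an
interval for $k=0$, with $n_0$ as large as we wish. From then on,
$A-1\le n_{k+1}/n_k\le2A+1$. As $n_{k+2}$ varies, the intervals of the next
level have length $1/(2n_{k+1})$ and are separated by gaps of the same
length. So each interval contains at least $A/3$ intervals of the next
level, and the gaps at level $k$ are at least a constant times
$(2A+1)^{-k}$. By the mass distribution principle \cite[Chapter 4]{Falconer},
the resulting Cantor set has dimension at least $\ln(A/3)/\ln(2A+1)$. This
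exceeds $t$ when $A$ is large.
\end{proof}

\end{document}
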